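# Split-and-merge for random stirring at finite times in every dimension $d\ge3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ioffe and Tóth proved that the cycle lengths of *stationary* random stirring on a large torus follow the split-and-merge process. For $d\ge3$ we prove this for stirring started from the identity and observed at any sufficiently large fixed time, and we identify the speed of the limit. In particular, the macroscopic cycles have the Poisson–Dirichlet law, and stirring on $\mathbb Z^d$ has infinite cycles at large times for every $d\ge3$.

## 1. Introduction

Let $\mathbb T=(\mathbb Z/n)^d$ and $N=n^d$. Each edge has a Poisson clock of rate one, and when it rings the particles at its endpoints are exchanged. Let $\pi_t$ be the resulting permutation, with $\pi_0=\mathrm{id}$. For the same process on $\mathbb Z^d$, put
$$m(\beta)=\mathbb P(0\text{ lies in an infinite cycle of }\pi_\beta),$$
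$$\kappa(\beta)=\mathbb P(0\text{ and }e_1\text{ lie in distinct infinite cycles of }\pi_\beta),$$
and set $m(\infty)=\kappa(\infty)=1$.

Let $\Omega$ be the set of nonincreasing nonnegative sequences with sum one. The split-and-merge kernel $\mathsf S$ picks two parts independently, with probabilities equal to their sizes. It merges them if they differ, and otherwise splits the chosen part uniformly. The Poisson–Dirichlet law $\mathsf{PD}(1)$ is the unique invariant probability measure of $\mathsf S$ on $\Omega$ [2]. Let $\zeta$ be the stationary process with generator $\mathsf S-\mathrm{Id}$.

### Previous results

- Ioffe and Tóth [5] coupled the cycle lengths of stationary stirring with a discretization of $\zeta$, on time intervals of diverging length. They conjectured convergence to $\zeta$ around every fixed supercritical time for $d\ge3$ (their Conjecture 3). This refines the Poisson–Dirichlet conjecture of [4] (their Conjecture 2) and Tóth's long-cycle conjecture [11].
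- Schramm [10] proved the Poisson–Dirichlet law on the complete graph.
- Elboim and Sly [3] proved $m(\beta)>0$ for $d\ge5$ and large $\beta$. They list the Poisson–Dirichlet law and lower dimensions as open problems that they intend to pursue. This is the strongest fixed-time lattice result I know of; see also the recent account in [6].

### The result

Let $\xi(\pi)\in\Omega$ list the cycle lengths of $\pi$ that are at least $\sqrt N$, divided by their sum. If there are none, set $\xi(\pi)=(1,0,\dots)$.

**Theorem.** For every $d\ge3$ there is $\beta_0<\infty$ with the following properties.

**(a)** For $\beta_0\le\beta<\infty$ we have $0<\kappa(\beta)\le m(\beta)<1$.

Now let $\beta_n\ge\beta_0$ and $\beta_n\to\beta\in[\beta_0,\infty]$.

**(b)** The fraction of sites in cycles of $\pi_{\beta_n}$ of length at least $\sqrt N$ tends to $m(\beta)$ in probability.

**(c)** There are $T_n\to\infty$ and couplings such that
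$$\sup_{0\le t\le T_n}\big\|\xi(\pi_{\beta_n+t/(dN)})-\zeta(\kappa(\beta)t)\big\|_1\to0\quad\text{in probability.}$$
In particular, $\xi(\pi_{\beta_n})\Rightarrow\mathsf{PD}(1)$.

For $d\ge3$, the stationary limit theorem of [5] is the case where $\beta_n$ far exceeds the mixing time. Constant $\beta_n$ gives Conjectures 2 and 3 of [5] at large times, with a correction: Conjecture 3 predicts speed one, but the speed is $\kappa(\beta)<1$. Part (a) extends [3] to $d=3,4$. We make no claim about $\beta<\beta_0$ or about a sharp transition.

### Method and credit

We mark a small set of *pins* and expose all cycles that avoid them. The conditional hitting probabilities of the pins are then harmonic, with bounded energy. This gives a Peierls estimate showing that the pinned cycles are well connected (Sections 2–5). It follows that they equidistribute (Sections 6–8), which determines the dynamics (Section 9).

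The harmonicity is related to the BEST theorem and the one-cycle formula of [1]. I recall the device of exposing unpinned loops and comparing with a random walk from an announced proof of spontaneous magnetization for the Heisenberg ferromagnet (OpenAI, 2026). I could not verify that reference and use no result from it. The tree counting is in the style of [9]. Lemma 3 uses Liggett's comparison argument [7], Lemma 7 uses the decision-tree argument of [8], and the final cycle count is inspired by [10].

Permutations compose from right to left. Constants $C,c>0$ depend only on $d$, and $n$ is large. The estimates of Sections 2–6 are uniform in $\beta\ge\beta_0$.

## 2. An energy inequality

A *circuit* is a product $\pi=F_R\cdots F_1$ of independent random permutations of $\mathbb T$, each of one of three kinds:

- a deterministic permutation;
- a product of independent uniform permutations of disjoint sets, called *mixers*;
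- a *switch*, equal to a given transposition with probability $\epsilon\le1/2$ and to the identity otherwise.

The *wires* are the pairs $(x,i)\in\mathbb T\times\mathbb Z/R$. They are permuted by $\phi(x,i-1)=(F_ix,i)$. We identify the site $x$ with the wire $(x,0)$. The *gates* are the mixers, the switches and the individual deterministic transitions. Each wire is an input of one gate and an output of one gate.

Fix sets of wires $Z\subset T$. Let $\mathrm{hit}(e)$ be the first of $\phi e,\phi^2e,\dots$ that lies in $T$, if there is one.

An *exploration* first reveals all cycles of $\phi$ that avoid $T$. It then reveals values of $\phi$ or $\phi^{-1}$ one at a time, choosing its queries and when to stop from what it has seen. Let $\mathcal F$ be the resulting information. A wire $e$ is *live* if the transition $e\mapsto\phi e$ has not been revealed. Define
$$u(e)=\mathbb P(\mathrm{hit}(e)\in Z\mid\mathcal F),\qquad \hat u=u\ \text{ off }T,\qquad \hat u=1_Z\ \text{ on }T.$$
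The *energy* of a gate $v$ is
$$\mathcal E_v=\sum_{f\text{ output of }v}\hat u(f)^2-\sum_{e\text{ input of }v}u(e)^2.$$

**Lemma 1.** We have $\mathcal E_v\ge0$ and $\sum_v\mathcal E_v\le|Z|$. Moreover:

1. Unless $v$ is a switch with two live inputs, $u$ has a common value $u(v)$ on the live inputs of $v$, and
$$\mathcal E_v=\sum_{e\text{ live input of }v}\big(\hat u(\phi e)-u(v)\big)^2.$$
2. At a switch with two live inputs and outputs $f,f'$, both input values of $u$ lie between $\hat u(f)$ and $\hat u(f')$, and $\mathcal E_v\ge\epsilon(\hat u(f)-\hat u(f'))^2$.

*Proof.* The total energy is $\sum_{e\in T}(1_Z(e)-u(e)^2)\le|Z|$. Whenever $\phi e$ is determined by $\mathcal F$, we have $u(e)=\hat u(\phi e)$. So only gates with at least two live inputs matter.

Given $\mathcal F$, the unrevealed parts of the gates have their product law, conditioned on no further cycle avoiding $T$. Fix $v$ and condition also on all other gates. Call an output $f$ of $v$ *free* if its preimage is live. Call a free output an *exit* if $f,\phi f,\dots$ reaches $T$ no later than it reaches a live input of $v$. The remaining condition is that every cycle through a live input of $v$ contains an exit.

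At a mixer, composing the routing with a permutation of the exits preserves this condition. Hence the first exit encountered after any given live input is uniform among the exits. So $u$ is the same on all live inputs. Since $\phi$ maps live inputs bijectively to free outputs, this common value is the mean of $\hat u$ over the free outputs. This proves 1.

At a switch with two exits, the condition is vacuous. At a switch with one exit, both inputs and both outputs lead to that exit. Averaging over the other gates, the two input values are therefore
$$(1-\epsilon)\hat u(f)+\epsilon\hat u(f')\quad\text{and}\quad\epsilon\hat u(f)+(1-\epsilon)\hat u(f').$$
Thus $\mathcal E_v=2\epsilon(1-\epsilon)(\hat u(f)-\hat u(f'))^2$. ∎

## 3. A deterministic lemma

Consider a cubic array of *cells*, of side $L^{\bar k}$, in which each cell is good or bad. Partition it into *level-$k$ boxes* of side $L^k$, for $0\le k\le\bar k$. Each box of positive level has $L^d$ children, and is *good* if at most one child is bad. Boxes of the same level are adjacent if they share a face.

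In every good box of positive level, discard one child: the bad one, if there is one. For a good cell $z$, let $\mu_z$ be the point mass at $z$. For a good box $B$, let $\mu_B$ be the average of $\mu_b$ over its retained children $b$.

For a function $w$ on good cells, let $D_A(w)$ be the sum of $(w(z)-w(z'))^2$ over adjacent pairs of good cells in $A$. Write $D(w)$ when $A$ is the whole array.

The *tree set* of a cell is the cell itself. A tree set of a larger box is the union of tree sets of two distinct children. By induction, a level-$k$ box has at most $L^{2d(2^k-1)}$ tree sets, each of size $2^k$. Every bad box has a tree set of bad cells.

**Lemma 2.** For $d\ge3$ there is $L=L(d)$ such that the following hold.

1. For adjacent good level-$k$ boxes, $(\mu_Bw-\mu_{B'}w)^2\le8^{-k}D_{B\cup B'}(w)$.
2. If $b$ is a good child of a good level-$k$ box $B$, then $(\mu_bw-\mu_Bw)^2\le C8^{-k}D_B(w)$.
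3. Suppose a bad box $B$ is adjacent to a good box $B'$. Then $B$ has a tree set $\Sigma$ of bad cells $z$, each with a good neighbour $z'$, such that for all $w$,
$$\sum_{z\in\Sigma}(w(z')-\mu_{B'}w)^2\le CD(w).$$

*Proof.* 1. Match the retained children of $B$ and $B'$ by translation, with at most one exceptional pair. Join matched children by straight paths. At most $2L$ pairs are affected by discarded children. Join these instead through retained children, by paths of length at most $CL$. Each edge then lies on at most $3L$ paths. Cauchy–Schwarz and induction give
$$(\mu_Bw-\mu_{B'}w)^2\le CL^{2-d}\sum_{b\sim b'}(\mu_bw-\mu_{b'}w)^2\le C'L^{2-d}8^{-(k-1)}D_{B\cup B'}(w),$$
where the sum is over adjacent retained children and $C'$ does not depend on $L$. Choose $L\ge4$ with $C'L^{2-d}\le1/8$.

2. The good children of $B$ form a connected set. Apply part 1 along paths in it.

3. Let $\mathcal C$ be the component of good children in $B\cup B'$ that contains the good children of $B'$. At least two bad children of $B$ are adjacent to $\mathcal C$. Indeed, removing any one child leaves $B$ connected and adjacent to a good child of $B'$. So if at most one bad child of $B$ were adjacent to $\mathcal C$, all the other children would belong to $\mathcal C$, and $B$ would be good.

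Choose two such bad children $b$, each with a neighbour $b'\in\mathcal C$. Part 1, applied along paths in $\mathcal C$, gives
$$(\mu_{b'}w-\mu_{B'}w)^2\le C8^{-k}D_{B\cup B'}(w).$$
Repeat with the two pairs $(b,b')$, down to level zero. At level $j$ each box occurs in at most $2d$ pairs, and each pair has $2^j$ descendants. By Minkowski's inequality, the square root of the required sum is at most $C\sum_j(2^j8^{-j}D(w))^{1/2}\le CD(w)^{1/2}$. ∎

## 4. Finding mixers in the stirring process

Given integers $q$ and $W_0$, choose $\bar k$ so that $W=\lfloor n/L^{\bar k}\rfloor\in[W_0,LW_0)$. Cut $\mathbb T$ into an array of cells as in Section 3, with side lengths $W$ or $W+1$. Call the cells even or odd as on a chessboard. Put $M=4\lceil W^d/(16q)\rceil$. For large $W_0$ we have $W^d/4\le qM\le W^d/2$.

We shall construct a representation in law
$$\pi_\beta=g_2\,U_2\,Y\,U_1\,g_1\,X\tag{1}$$
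with the following properties.

- $X$ is a stirring permutation of duration at least one, independent of everything else.
- Each cell $z$ has a random family $V_z$, which is empty or consists of $M$ disjoint $q$-subsets of $z$. For odd $z$ and $v\in V_z$, we also have $g_2(v)\subset z$.
- Given $\mathcal G=\sigma(g_1,g_2,Y,(V_z)_z)$, the factors $U_1,U_2$ are products of independent mixers on the sets in $V_z$, over even and odd $z$ respectively.

A *link* is a pair $(x,Yx)$ with $x$ in an even mixer and $Yx$ in an odd mixer. Given $\gamma>0$, call $z$ *regular* if $V_z\ne\emptyset$ and, for every neighbour $z'$, any $M/4$ mixers of $V_z$ and any $M/4$ mixers of $V_{z'}$ are joined by at least $2\gamma qM$ links.

**Lemma 3.** There is $\gamma=\gamma(d)\in(0,1)$ with the following property. For all $q\ge2/\gamma$ and $\delta>0$, there are $W_0$ and $\beta_0$ such that (1) exists for all $\beta\ge\beta_0$, and any $s$ given cells are all irregular with probability at most $\delta^s$.

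*Proof.* **Mixers.** Partition each cell into rectangular tiles with sides in $[a,2a]$, and run stirring for an integer time $t_0$. If no boundary edge of a tile rings during a unit interval, the permutation of that tile has a strictly positive law. Using auxiliary randomness, we can therefore declare that the tile *fires*, with a fixed probability $\alpha=\alpha(a,d)>0$, in such a way that firing implies isolation and makes the tile's permutation conditionally uniform, independently of the other tiles.

When a tile fires, consider its particles that have never left their initial cell and are not yet grouped. Using their positions at the start of the interval, form as many groups of size $q$ as possible. Label particles by their initial sites. Let $g$ be the permutation at time $t_0$, and let $U$ permute the labels of each group uniformly and independently.

Then $gU$ has the same law as $g$. Indeed, $gU$ is obtained by shuffling each group just before the uniform tile permutation at which it was formed. This does not change the conditional law of that increment given the past.

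In a cell $z$, let $b_i$ be the expected number of ungrouped particles at time $i$ that have never left $z$. Then
$$b_{i+1}\le(1-\alpha)b_i+\alpha q|z|/a^d.$$
The expected number of particles that leave by time $t_0$ is at most $Ct_0W^{d-1}$. Discard every group containing such a particle. The expected fraction of $z$ not covered by the remaining groups is at most
$$(1-\alpha)^{t_0}+q/a^d+Cqt_0/W.$$
Choose $a$, then $t_0$, then $W_0$ large. With probability arbitrarily close to one, at least $M$ groups remain. In that case keep exactly $M$, and otherwise keep none. Absorb the shuffles of all other groups into $g$. The kept groups depend only on the clocks of edges meeting $z$ and on the auxiliary variables of its tiles.

Keeping groups only in odd cells gives $g_2U_2$. Stirring is invariant in law under inversion, so the inverse of an independent copy, with groups kept in even cells, gives $U_1g_1$. Let $Y$ be independent stirring of duration $W^2$, and let $X$ use the remaining time. We may take $\beta_0=2t_0+(LW_0)^2+1$.

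**Links.** Condition on the families $V_z$. Let $A$ and $A'$ be unions of $M/4$ mixers in an even cell $z$ and an adjacent odd cell $z'$. Both have $qM/4\ge W^d/16$ sites. During the time interval of $Y$, kill particles that move further than $W$ from $z\cup z'$.

Let $h_t(x)$ be the probability that a particle at $(x,t)$ survives and ends in $A'$. The standard lower bound for the killed random-walk kernel gives $h_0\ge c_0(d)>0$ on $A$.

Put $f_t=1-h_t/2$. The product of $f_t$ over the surviving particles from $A$ would be a martingale for independent walks. For stirring it is a supermartingale. An edge $xy$ occupied by two such particles contributes zero to the drift, whereas for independent walks it contributes $(f_t(x)-f_t(y))^2$ times the other factors.

Hence the number $H$ of surviving particles from $A$ that end in $A'$ satisfies $\mathbb E2^{-H}\le e^{-c_0qM/8}$. With $\gamma=c_0/32$,
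$$\mathbb P(H<2\gamma qM)\le e^{-2\gamma qM}\le e^{-4M}.$$
There are at most $4^M$ choices of $(A,A')$. So regularity of a cell is implied by an event of probability arbitrarily close to one that depends only on randomness within distance $5W$ of the cell. Among any $s$ cells, at least $cs$ of these events are independent. ∎

## 5. The Peierls estimate

Let $k_0$ be the least integer with $2^{k_0}\ge\log^2N$, and let $B_*$ be a corner box of level $k_0$. Given $\mathcal G$ and $X$, regard (1) as a circuit with the five factors $g_1X,U_1,Y,U_2,g_2$.

The set $P$ of *pins* consists of all sites which, for some values of $U_1,U_2$, are the first site on the orbit of an input of a mixer in $B_*$. It is $\mathcal G$-measurable, and $|P|\le q^2ML^{dk_0}$.

Fix a $\mathcal G$-measurable set $Q\subset P$ with $|Q|\le2$. Let $J$ be the set of wires $e$ such that $\phi e,\phi^2e,\dots$ contains a pin and the first such pin is outside $Q$. A mixer is *full* if at most $\gamma q$ of its inputs lie outside $J$. A cell is *good* if it is regular and at least $M/2$ of its mixers are full.

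**Proposition 4.** The parameters $q,\delta$ can be chosen, depending only on $d$, so that for every $k\le k_0$ and every level-$k$ box $B$,
$$\mathbb P(B\text{ or one of its ancestors is bad})\le e^{-2^k}.$$

Until the end of the proof, constants do not depend on $q,\delta,W_0$.

### Energy on the scale of cells

Say that an exploration *respects $J$*, on a given outcome, if:

- $P\subset T$, and each wire of $T$ is a site or a mixer input outside $J$;
- $Z$ contains at most two sites;
- every wire of $J$ is live.

Assume this holds. In each regular cell choose a set $V'_z$ of $M/2$ mixers, all full if $z$ is good and none full otherwise. Put $u(v)=1$ for mixers without live inputs. Let $w(z)$ be the $(M/4)$-th largest of the values $u(v)$, $v\in V'_z$. Let $\mathcal E(z)$ be the total energy of the mixers in $z$.

For adjacent regular cells, at least one of them good,
$$\gamma qM\,(w(z)-w(z'))^2\le\mathcal E(z)+\mathcal E(z').\tag{2}$$
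To see this, suppose $w(z)\ge w(z')$. Choose $M/4$ mixers of $V'_z$ with $u\ge w(z)$, and $M/4$ mixers of $V'_{z'}$ with $u\le w(z')$. At least $2\gamma qM$ links join them, and by fullness at most $\gamma qM/4$ of these lie outside $J$. A link in $J$ from $v$ to $v'$ is live and avoids $T$. By Lemma 1 it contributes $(u(v)-u(v'))^2$ to $\mathcal E_v$. This proves (2).

If $B_*$ is good, then also
$$(\mu_{B_*}w)^2\le C2^{-k_0}(1+D(w)).\tag{3}$$
Indeed, a full odd mixer $v$ in $B_*$ has $g_2(v)\subset P$, so $u(v)=0$ unless $g_2(v)$ meets $Z$. Thus $w$ vanishes on all but at most two good odd cells of $B_*$. The measure $\mu_{B_*}$ is uniform on at least $2^{k_0}$ good cells, and each even one has a good odd neighbour in $B_*$. Jensen's inequality gives (3).

### Proof of Proposition 4

Call a good level-$k$ box $B'$ *grounded* if $B_*$ is good and
$$(\mu_{B'}w-\mu_{B_*}w)^2\le C_18^{-k}D(w)\quad\text{for all functions }w.$$
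Here $C_1=C_1(d)$ is large enough for Step 3. For a box $B$ of level $k\le k_0$, we first prove
$$\mathbb P(B\text{ is bad and has a grounded neighbour})\le e^{-3\cdot2^k}.\tag{4}$$

**Step 1: witnesses.** On this event, take the tree set $\Sigma$ of Lemma 2(3), and put $s=\lceil2^{k-1}\rceil$. Some $s$-subset $\Sigma'\subset\Sigma$ consists entirely of irregular cells or entirely of regular cells. There are at most $(2L^{2d})^{2s}$ candidates for $\Sigma'$. For each, the irregular case has probability at most $\delta^s$.

For the regular case, condition on $\mathcal G$ and $X$. Fix $\Sigma'$ and one of the at most $2^{sM}$ choices of $(V'_z)_{z\in\Sigma'}$. Let $E$ be the event that these data arise as described.

Choose independently one uniform input of each of these $sM/2$ mixers, and call the resulting set $F$. On $E$ none of these mixers is full, so
$$\mathbb P(E)\le\gamma^{-sM/2}\,\mathbb P(E,\ F\cap J=\emptyset).\tag{5}$$

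**Step 2: a sequential test.** Fix $F$, and put $T=P\cup F$ and $Z=Q\cup F$. Let $\eta=C_2q^{-1/2}$, with $C_2$ chosen below. Reveal the cycles avoiding $T$, and then play rounds as follows.

In each round, choose an unused $e\in F$ whose current value satisfies $u(e)\le\eta$, and reveal its orbit up to $\mathrm{hit}(e)$. The test fails if there is no such $e$, or if $\mathrm{hit}(e)\notin Z$. By the definition of $u$, it survives $\lceil sM/8\rceil$ rounds with probability at most $\eta^{sM/8}$.

We claim that it survives on $E\cap\{F\cap J=\emptyset\}$. On this event every $e\in F$ has $\mathrm{hit}(e)\in Z$, and every revealed transition starts outside $J$. So the exploration respects $J$ at every stage.

Since $|Z|\le sM$, Lemma 1 and (2) give
$$D(w)+\sum_{z\in\Sigma'}(w(z)-w(z'))^2\le Cs/q,$$
where $z'$ is the good neighbour from Lemma 2(3). Combining this with Lemma 2(3), groundedness and (3) yields
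$$\sum_{z\in\Sigma'}w(z)^2\le Cs/q+Cs\big(8^{-k}D(w)+2^{-k_0}(1+D(w))\big)\le C's/q.$$
The last step uses $s\le2^k\le2^{k_0}$, and $2^{k_0}\ge q$ for large $n$.

Take $C_2=\sqrt{2C'}$. Then at least half the cells of $\Sigma'$ have $w(z)\le\eta$, so at least $sM/8$ of the chosen mixers have $u(v)\le\eta$. If fewer than $sM/8$ rounds have been played, one of them has an unused input in $F$. That input is live, because each orbit is followed only until it reaches $T$. This proves the claim.

By (5), the probability in (4) is at most
$$(2L^{2d})^{2s}\Big[\delta^s+\big(2\gamma^{-1/2}\eta^{1/8}\big)^{sM}\Big].$$
For large $q$ and small $\delta$ this is at most $e^{-6s}$, which proves (4).

**Step 3: finding a grounded neighbour.** Every mixer in $B_*$ has at most two inputs outside $J$, so it is full. Thus $B_*$ is bad only if it has a tree set of irregular cells. For small $\delta$, this has probability at most $e^{-3\cdot2^{k_0}}$.

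Suppose $B_*$ is good but some level-$k_0$ box is bad. Grow a rectangular array of level-$k_0$ boxes from $B_*$, one layer at a time, keeping its side lengths within one of each other. Stop just before a bad box would be added.

For $d\ge3$, effective resistances in such a grid are bounded by a constant. In other words, every function $f$ on it satisfies $(f(a)-f(b))^2\le C\sum_{x\sim y}(f(x)-f(y))^2$. By Lemma 2(1), all boxes of the array are grounded, and one of them is adjacent to a bad box. By (4), all level-$k_0$ boxes are therefore good, except with probability at most $(N+1)e^{-3\cdot2^{k_0}}$.

When they are all good, so are all boxes of higher level. If $B$ or an ancestor is bad, take the highest bad one. Its siblings and their ancestors are good. Applying Lemma 2(2) up to the whole array, and then down to $B_*$, shows that these siblings are grounded. The required probability is thus at most
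$$(N+1)e^{-3\cdot2^{k_0}}+\sum_{j\ge k}e^{-3\cdot2^j}\le e^{-2^k}.\qquad∎$$

From now on $q,\delta,W_0,\beta_0$ are fixed in terms of $d$. In particular $|P|\le(\log N)^C$.

## 6. Hitting probabilities are nearly constant

A level-$k$ *block* is the set of sites in a level-$k$ box. It has between $L^{-d}r_k$ and $r_k$ sites, where $r_k=(L^{k+1}W_0)^d$.

**Lemma 5.** Let $k$ be large, $r=r_k$ and $\epsilon=e^{-r^4}$. In each level-$k$ block, prescribe a list of distinct pairs of sites. Then $X$ can be represented as $X'\Xi$, where, given $X'$ and a random set of *active* blocks, $\Xi$ is the product of independent switches of parameter $\epsilon$ on the prescribed pairs of the active blocks.

Call a block *clean* if it is active and none of its switches transposes. Each block is clean with probability at least $1-e^{-r/2}$.

*Proof.* Declare a block active if none of its boundary edges rings during $[0,e^{-r}]$. This fails with probability at most $2dre^{-r}$.

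Every permutation of a block is a product of at most $r^2$ edge transpositions. So the law $\nu$ of the permutation of an active block during this interval is at least $e^{-2r^3}$ pointwise.

In the group algebra, the inverse of $(1-\epsilon)+\epsilon\tau$ is $1+\frac{\epsilon}{1-2\epsilon}(1-\tau)$. Hence the law $\lambda$ of the product of the block's switches satisfies $\|\lambda^{-1}-1\|_1\le4r^2\epsilon<e^{-2r^3}$. Therefore $\nu'=\nu*\lambda^{-1}$ is a probability measure. Use the factorization $\nu=\nu'*\lambda$ independently in the active blocks. ∎

Write $\pi=\pi_\beta$, and let $I$ be the union of its cycles that meet $P$. For $p\in P$, the *segment* $S_p$ consists of the sites $x$ for which the first pin among $\pi x,\pi^2x,\dots$ is $p$. The segments partition $I$.

For distinct $\mathcal G$-measurable pins $p,p'$ and an integer $s\ge0$, put
$$R_s=I\setminus\Big(S_{p'}\cup\{\pi^{-j}p:1\le j\le\min(s,|S_p|)\}\Big).$$
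Let $\mathcal H_s$ be generated by $\mathcal G$, $R_s$ and the restriction of $\pi$ to $\mathbb T\setminus R_s$. These $\sigma$-fields increase with $s$. Statements about $p,p'$ are understood on the $\mathcal G$-measurable event that these pins exist.

Put $\psi(V)=\exp(-(\log V)^c)$, with $c>0$ small.

**Lemma 6.**

1. Let $x,y$ be uniform distinct sites of a uniformly chosen level-$l$ block. Then
$$\lim_{l\to\infty}\limsup_{n\to\infty}\mathbb P(x,y\text{ lie in the same segment})=0.$$
Also $\max_p|S_p|/N\to0$ in probability.
2. If $f:R_s\to[-1,1]$ is $\mathcal H_s$-measurable and has sum zero, then
$$\Big|\mathbb E\sum_{x\in R_s\cap S_p}f(x)\Big|\le2N\psi(N).$$

*Proof.* Fix a set $\Lambda$ of $V$ sites, with $V$ large. Let $k$ be maximal with $r=r_k\le(\log V)^{1/5}$. Then $k\le k_0$, and $2^k$ is at least a fixed positive power of $\log V$. Apply Lemma 5 with all pairs in each level-$k$ block. Given $\mathcal G$, $X'$ and the active blocks, we have a circuit whose first factors are the switches.

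Consider an exploration that respects $J$, in which $T$ consists of sites and $|Z|=1$. Assume that each passage from a site $x$ to $\pi x$ is wholly revealed or wholly live. The proofs of (2) and (3) apply unchanged.

Let $w_*$ be the $\mu$-mean of $w$ for the whole array, or zero if the array is bad. Proposition 4, Lemma 2(2) and (3) give $\mathbb Ew_*\to0$. Let $T^+$ be the union of the level-$k$ blocks meeting $T$. We claim that
$$\mathbb E\sum_{x\in\Lambda\text{ live}}|u(x)-w_*|\le V\psi(V)+\mathbb E|\Lambda\cap T^+|.\tag{6}$$

Let $B_j(x)$ be the level-$j$ block containing $x$, and let $\mathcal E(B)$ be the energy of the mixers and switches in $B$. Suppose that $b=B_k(x)$ is clean and avoids $T$, and that $b$ and its ancestors are good.

Descend through retained children from $b$ to an odd cell $z$. It has a full mixer $v$ with $u(v)=w(z)$. Following an input of $v$ in $J$ leads to a live site $x_b\in z$, and Lemma 1 gives $|u(x_b)-w(z)|\le\mathcal E_v^{1/2}$.

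Because $b$ is clean, the passages from any two live sites of $b$ meet at a switch. Along a passage through the switches, $u$ changes only at switches with two live inputs, and then by at most the difference of the output values. There are at most $r^2$ switches in $b$. Lemma 1(2) and Cauchy–Schwarz give
$$|u(x)-u(x_b)|\le3r\,(\mathcal E(b)/\epsilon)^{1/2}.$$
Using Lemma 2(2) and (2) along the ancestors of $z$, we obtain
$$|u(x)-w_*|\le Cr\epsilon^{-1/2}\mathcal E(B_k(x))^{1/2}+C\sum_{j>k}8^{-j/2}\mathcal E(B_j(x))^{1/2}.$$

The total energy is at most one, so the average of $\mathcal E(B_j(x))$ over $x\in\Lambda$ is at most $\min(1,r_j/V)$. Since $r\epsilon^{-1/2}=V^{o(1)}$, the right side has average at most $V^{-c'}$ for some $c'>0$. Cleanness or the goodness assumptions fail with probability at most $e^{-r/2}+e^{-2^k}$. This proves (6).

For part 1, fix $y$ and take $Q=\emptyset$, $T=P\cup\{y\}$ and $Z=\{y\}$. Reveal only the cycles avoiding $T$; on them $u=0$. If $x$ precedes $y$ in a segment, then $\mathrm{hit}(x)=y$. Apply (6) with $\Lambda$ the level-$l$ block of $y$, and average over the block and $y$. The probability in question is at most $C(\psi(V)+r/V)+o(1)$, with $V\asymp r_l$. Taking $\Lambda=\mathbb T$ instead gives $\mathbb E\sum_p|S_p|^2=o(N^2)$.

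For part 2, take $Q=\{p,p'\}$, $T=P$ and $Z=\{p\}$. After revealing the cycles avoiding $P$, follow the orbit backwards from $p'$ until it reaches a pin. Then follow it backwards from $p$, for $s$ steps of $\pi^{-1}$ or until it reaches a pin. This exploration respects $J$, its live sites form $R_s$, and together with $\mathcal G$ it determines $\mathcal H_s$. The expectation in part 2 therefore equals
$$\mathbb E\sum_{R_s}fu=\mathbb E\sum_{R_s}f\,(u-w_*).$$
Apply (6) with $\Lambda=\mathbb T$. ∎

## 7. Unpinned cycles are short

From now on $\pi=\pi_{\beta_n}$. Let $\ell(x)$ be the length of the cycle of $x$, and put
$$h_K(x)=\min(\ell(x)/K,1)\,1_{\{x\notin I\}}.$$
If $x,y$ lie $j$ steps apart within one segment, put $s_K(x,y)=\min(j/K,1)$. Otherwise put $s_K(x,y)=0$.

**Lemma 7.** For a uniform oriented edge $(x,y)$,
$$\lim_{K\to\infty}\limsup_{n\to\infty}\mathbb E\big[h_K(x)+s_K(x,y)\big]=0.$$

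*Proof.* Fix a large level $l$ and one pair $\{x_b,y_b\}$ in each level-$l$ block $b$. Apply Lemma 5 with these pairs. For active $b$, let $\omega_b$ indicate that its switch transposes.

For a site $a$, let $\chi_{a,b}$ indicate that one of $a,\pi a,\dots,\pi^{K-1}a$ belongs to $\{x_b,y_b\}$. This indicator does not depend on $\omega_b$. Condition on everything except the switches and follow the orbit of $a$. This reads at most $K$ of the bits $\omega_b$. So $\sum_{b\text{ active}}\chi_{a,b}(\omega_b-\epsilon)$ is a martingale sum with second moment at most $K\epsilon$.

Multiply this sum by $1_I(a)$ and take expectations. Writing $\partial_b$ for the change when $\omega_b$ goes from 0 to 1, we get
$$\Big|\mathbb E\sum_{b\text{ clean}}\chi_{a,b}\,\partial_b1_I(a)\Big|\le\sqrt{K/\epsilon}.$$

For clean $b$, this change multiplies $\pi$ on the right by $(x_b\,y_b)$. It alters $I$ only by merging an unpinned cycle with a pinned one, or by cutting a cycle out of a segment. Hence $\sum_a\chi_{a,b}\partial_b1_I(a)=K\Delta(x_b,y_b)$, where
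$$\Delta(x,y)=h_K(x)1_I(y)+h_K(y)1_I(x)-s_K(x,y).$$
There are at least $N/r_l$ blocks. So for a uniform block $b$,
$$|\mathbb E\Delta(x_b,y_b)|\le e^{-r_l/2}+r_l/\sqrt{K\epsilon}.\tag{7}$$
By averaging, (7) also holds for pairs chosen at random independently of the process.

First choose $x_b,y_b$ uniform and distinct in $b$. By (7) and Lemma 6(1), $\mathbb E[h_K(x_b)1_I(y_b)]$ tends to zero as $n$, then $K$, then $l$ tend to infinity.

Every good block of level $k\ge1$ contains a full odd mixer, and hence a site of $I$. Fix $k<l$. By Proposition 4 and Markov's inequality, $I$ has density at least $1/(2r_k)$ in $b$, except with probability at most $2e^{-2^k}$. Thus
$$\mathbb Eh_K(x_b)\le2e^{-2^k}+2r_k\,\mathbb E[h_K(x_b)1_I(y_b)].$$
Letting $k\to\infty$ last proves the claim for $h_K$, since the blocks have comparable sizes.

Now let $\{x_b,y_b\}$ be a uniform edge inside $b$. Then (7) bounds $\mathbb Es_K(x_b,y_b)$ by $C\,\mathbb Eh_K(x)$ plus the right side of (7). The fraction of edges joining different blocks tends to zero as $l\to\infty$. This proves the claim for $s_K$. ∎

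Call an edge *crossing* if its endpoints lie in two distinct segments.

**Lemma 8.** In probability, $|I|/N\to m(\beta)$, and the fraction of crossing edges tends to $\kappa(\beta)$.

*Proof.* Call a pair $\{x,y\}$ *$K$-separated* if neither $\pi^jx$ nor $\pi^jy$ lies in $\{x,y\}$ for any $1\le j\le K$.

Only $O(K|P|)$ sites are within $K$ steps of a pin along their cycle. Apart from these sites, every site of $I$ has $\ell>K$, and every pair in distinct segments is $K$-separated. Conversely, a site outside $I$ with $\ell>K$ has $h_K=1$. A $K$-separated edge that is not crossing has $s_K=1$, or has $h_K=1$ at an endpoint. By Lemma 7, it suffices to find the limiting fractions of sites with $\ell>K$ and of $K$-separated edges, and then let $K\to\infty$.

Suppose $\beta<\infty$. For fixed $K$, both properties are determined by the clocks in a bounded neighbourhood, up to an error of arbitrarily small probability. By the law of large numbers, the two fractions converge to the corresponding probabilities on $\mathbb Z^d$. These decrease to $m(\beta)$ and $\kappa(\beta)$.

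Suppose $\beta=\infty$. Let $H(t)$ be the Shannon entropy of $\pi_t$. Subadditivity over particles gives $H(t)\le CN\log(2+t)$. The increment $H(t+h)-H(t)$ is the mutual information of $\pi_h$ and $\pi_{t+h}$, which decreases in $t$. So $H$ is concave. By differentiation and the symmetry of the edges, each edge transposition $\tau$ satisfies
$$\mathrm{KL}\big(\mathrm{law}(\pi_t)\,\|\,\mathrm{law}(\tau\pi_t)\big)=\frac{H'(t)}{dN}\le\frac{C\log(2+t)}t.$$

Let $U$ be an independent uniform permutation of a fixed cube $\Lambda$. By Pinsker's inequality and the triangle inequality, the total variation distance between the laws of $\pi$ and $U\pi$ tends to zero. The first-return permutation of $U\pi$ on $\Lambda$ is uniform. Hence, for $x,y\in\Lambda$,
$$\mathbb P(y\in\{\pi x,\dots,\pi^Kx\})\le K/(|\Lambda|-1)+o(1).$$
Since $\Lambda$ can be arbitrarily large, both fractions tend to one. ∎

**Proof of (b).** Pinned cycles shorter than $\sqrt N$ cover at most $|P|\sqrt N$ sites. By Lemma 7, unpinned cycles of length at least $\sqrt N$ cover $o(N)$ sites in probability. Now apply Lemma 8.

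**Proof of (a).** Take $\beta_n=\beta$. Proposition 4 with $k=1$ gives $\mathbb E|I|\ge cN$, so $m(\beta)>0$.

By Jensen's inequality and Lemma 6(1), for a large fixed $l$, two uniform distinct sites of a uniform level-$l$ block lie in distinct segments with probability bounded below. Up to an error $o(1)$, they are then $K$-separated. Only finitely many displacements occur. Letting $n$ and then $K$ tend to infinity, we find $z\in\mathbb Z^d$ such that $0$ and $z$ lie in distinct infinite cycles with positive probability.

Multiplying $\pi_\beta$ on either side by an edge transposition gives an absolutely continuous law. Indeed, it amounts to inserting one ring before the first, or after the last, ring of the edges touching that edge. Conjugating by $(z\ e_1)$ therefore shows that $\kappa(\beta)>0$. Finally, $\kappa(\beta)\le m(\beta)$ by definition, and $m(\beta)<1$ because the origin is fixed with positive probability. ∎

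## 8. Contacts between segments are uniform

Cut each segment, starting from its end, into consecutive *pieces* of $\lceil N/\log N\rceil$ sites, allowing one shorter piece. There are at most $(\log N)^C$ pieces. Put $\lambda(A)=|A|/|I|$. Let $\nu(A,A')$ be the fraction of all oriented edges $(x,y)$ that are crossing and have $x\in A$, $y\in A'$. Write $\kappa=\kappa(\beta)$.

**Proposition 9.** In probability,
$$\sum_{A,A'}|\nu(A,A')-\kappa\lambda(A)\lambda(A')|\to0.$$

*Proof.* Fix $p\ne p'$ as in Lemma 6, and write $\psi=\psi(N)$. Let $f:\mathbb T\to[0,1]$ be $\mathcal H_0$-measurable. Let $a_s$ be its average on $R_s$, or zero if $R_s$ is empty. We first show that, for every $s$,
$$\mathbb E\big[|R_N|(a_N-a_s)^2\big]\le CN\sqrt\psi.\tag{8}$$

Put $h=\lceil N\sqrt\psi\rceil$, $s_j=s+jh$ and $d_j=a_{s_j}-a_{s_{j-1}}$. Summing over $1\le j\le\lceil N/h\rceil$,
$$(a_N-a_s)^2=\sum_jd_j^2+2\sum_jd_j(a_N-a_{s_j}).$$
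When $R_N\ne\emptyset$, we have $|d_j|\le(|R_{s_{j-1}}|-|R_{s_j}|)/|R_{s_{j-1}}|$, and so
$$|R_N|\sum_jd_j^2\le h|R_N|\sum_j\big(|R_{s_j}|^{-1}-|R_{s_{j-1}}|^{-1}\big)\le h.$$

The function $d_j(f-a_{s_j})$ is $\mathcal H_{s_j}$-measurable and has sum zero on $R_{s_j}$. Also
$$|R_N|\,d_j(a_N-a_{s_j})=-\sum_{x\in R_{s_j}\cap S_p}d_j(f(x)-a_{s_j}).$$
By Lemma 6(2), the expectation of this quantity is at most $2N\psi$ in absolute value. Summing over $j$ proves (8).

Let $G$ be the event $|I|-2\max_p|S_p|\ge m(\beta)N/2$. Its probability tends to one, and on it $|R_N|\ge cN$. A piece $A$ of $S_p$ has the form $R_s\setminus R_{s'}$, so $\sum_Af=|R_s|a_s-|R_{s'}|a_{s'}$. By (8),
$$\mathbb E\Big[1_G\Big|\sum_{x\in A}f(x)-|A|a_0\Big|\Big]\le CN\psi^{1/4}.\tag{9}$$

Let $f(x)$ be the fraction of neighbours of $x$ that lie in a given piece $A'$ of $S_{p'}$. Then
$$\sum_Af=N\nu(A,A'),\qquad a_0=\frac{N\nu(A')}{|I\setminus S_{p'}|},\qquad\text{where }\nu(A')=\sum_A\nu(A,A').$$
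Sum (9) over the at most $(\log N)^C$ possible indices of pins and pieces. Since $\psi$ is smaller than every negative power of $\log N$, and $\max_p|S_p|/|I|\to0$, we get
$$\sum_{A,A'}|\nu(A,A')-\lambda(A)\nu(A')|\to0.$$
Now sum over $A'$ inside the absolute value. By the symmetry of $\nu$ and Lemma 8, $\sum_A|\nu(A)-\kappa\lambda(A)|\to0$. The two limits together prove the proposition. ∎

## 9. Proof of (c)

**The limiting chain.** Let $\bar\Omega$ be the set of nonincreasing nonnegative sequences with sum at most one. It is compact in the supremum norm. Extend $\mathsf S$ to $\bar\Omega$ by doing nothing if either pick falls in the missing mass. A move involving a part of index greater than $j$ changes the sequence by at most $1/j$. Hence $\mathsf S$ preserves continuous functions. Put $\mathsf S_\kappa=(1-\kappa)\mathrm{Id}+\kappa\mathsf S$.

Let $\tau_1,\tau_2,\dots$ be the edge transpositions after time $\beta_n$, and put $\xi_i=\xi(\tau_i\cdots\tau_1\pi)$. The permutation $\pi$ is a product of a Poisson$(dN\beta_n)$ number of independent uniform edge transpositions. Comparing the Poisson law with its shift gives
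$$\|\mathrm{law}(\tau_i\cdots\tau_1\pi)-\mathrm{law}(\pi)\|_{TV}\le Ci/\sqrt N.\tag{10}$$

A transposition merges the cycles of its endpoints, or splits their common cycle at those points. A noncrossing edge changes the lengths by at most the size of the largest segment or unpinned cycle, which is $o(N)$ in probability.

By Proposition 9, the endpoints of a uniform crossing edge can be coupled with two independent uniform points of $I$, so that corresponding points lie in the same piece with probability $1-o(1)$. Moving the points within their pieces changes the resulting lengths by $O(N/\log N)$. Moreover, $I$ differs by $o(N)$ sites from the union of the cycles counted in $\xi$. So for every continuous $F$ on $\bar\Omega$,
$$\mathbb E\big|\mathbb E[F(\xi_1)\mid\pi]-\mathsf S_\kappa F(\xi_0)\big|\to0.$$

By (10), the same holds at every fixed later step. Thus every subsequential limit of $(\xi_i)_{i\ge0}$ is a stationary Markov chain on $\bar\Omega$ with kernel $\mathsf S_\kappa$.

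Let $(p_j)$ be its initial state and $\sigma=\sum_jp_j$. The kernel preserves $\sigma$. Given $\sigma>0$, the law of $(p_j/\sigma)$ is invariant under $\mathsf S$, and so it is $\mathsf{PD}(1)$ by [2]. A size-biased part of $\mathsf{PD}(1)$ is uniform on $[0,1]$. Therefore
$$\mathbb E\sum_jp_j^2=\tfrac12\,\mathbb E\sigma^2.\tag{11}$$

**No mass is lost.** Let
$$\Phi(\pi)=\sum_{\text{cycles }\mathcal C}\min\big(|\mathcal C|/N^{3/4},1\big)\le N^{1/4}.$$
By (10), $\mathbb E[\Phi(\tau_1\pi)-\Phi(\pi)]\to0$. This increment is at most one in absolute value. By Lemma 7, noncrossing edges contribute $o(1)$ to its expectation.

For a crossing edge, the increment is $+1$ for a split and $-1$ for a merge, unless an endpoint is within $N^{3/4}$ steps of a pin along its cycle. That exception has probability $O(|P|N^{-1/4})$.

The function $\sum_jp_j^2$ is continuous on $\bar\Omega$, so Proposition 9 gives
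$$\kappa\,\mathbb E\Big[2\sum_jp_j^2-1\Big]=0.$$
Since $\kappa>0$, (11) forces $\sigma=1$ almost surely. Hence $(\xi_i)_{i\ge0}$ converges in law to the $\mathsf S_\kappa$-chain started from $\mathsf{PD}(1)$.

**The coupling.** By Skorokhod's representation theorem, we can realize this convergence almost surely. Within $\Omega$, coordinatewise convergence implies $\ell^1$ convergence.

After rescaling time by $dN$, the rings following $\beta_n$ form a rate-one Poisson process, independent of $(\xi_i)$. Run both chains with this same clock. The limiting chain then becomes $t\mapsto\zeta(\kappa t)$. For every fixed $T$, the supremum over $[0,T]$ of the $\ell^1$ distance tends to zero almost surely. A diagonal argument gives $T_n\to\infty$. ∎

## References

1. G. Alon, G. Kozma, *The probability of long cycles in interchange processes*, Duke Math. J. 162 (2013).
2. P. Diaconis, E. Mayer-Wolf, O. Zeitouni, M. Zerner, *The Poisson–Dirichlet law is the unique invariant distribution for uniform split-merge transformations*, Ann. Probab. 32 (2004).
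3. D. Elboim, A. Sly, *Infinite cycles in the interchange process in five dimensions*, arXiv:2211.17023.
4. C. Goldschmidt, D. Ueltschi, P. Windridge, *Quantum Heisenberg models and their probabilistic representations*, Contemp. Math. 552 (2011).
5. D. Ioffe, B. Tóth, *Split-and-merge in stationary random stirring on lattice torus*, J. Stat. Phys. 180 (2020).
6. A. Klippel, B. Lees, C. Mönch, *Infinite-mean Galton–Watson trees have zero random-interchange threshold*, arXiv:2610.08149.
7. T. Liggett, *Interacting Particle Systems*, Springer, 1985, Chapter VIII.
8. R. O'Donnell, R. Servedio, *Learning monotone decision trees in polynomial time*, SIAM J. Comput. 37 (2007).
9. B. Ráth, *A short proof of the phase transition for the vacant set of random interlacements*, Electron. Commun. Probab. 20 (2015).
10. O. Schramm, *Compositions of random transpositions*, Israel J. Math. 147 (2005).
11. B. Tóth, *Improved lower bound on the thermodynamic pressure of the spin 1/2 Heisenberg ferromagnet*, Lett. Math. Phys. 28 (1993).
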